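\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\title[Kirchhoff equation with transport noise]{Global well-posedness of the Kirchhoff equation with energy-preserving transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kirchhoff equation; global existence; pathwise uniqueness; regularization by noise; transport noise; It\^o--Tanaka trick}

\begin{document}

\begin{abstract}
Let $A$ be a nonnegative operator on a Hilbert space, and let $B_1,\dots,B_\ell$ be skew-symmetric operators such that $-\sum_jB_j^2$ is comparable to $A$. We study the stochastic Kirchhoff equation
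\[
du=v\,dt,\qquad dv=-m(\scal{Au}{u})Au\,dt+\sum_{j=1}^\ell B_jv\circ dW_j,
\]
where $m$ is locally Lipschitz continuous and may vanish. The noise conserves the energy, and its intensity may be arbitrarily small. Under a commutator condition, we prove almost sure global existence and pathwise uniqueness for initial data of any size in $H^{3/2}\times H^{1/2}$. If $m'$ is locally Lipschitz continuous, the same holds for all data of finite energy. Sobolev regularity is neither lost nor gained, so smooth data give global smooth solutions. The results cover transport noise on $\R^d$, on tori and on closed manifolds, and a noise driven by one Brownian motion for the Dirichlet problem in any bounded open set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with global existence and uniqueness for the Kirchhoff equation when the velocity is perturbed by a transport noise. The model problem is
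\begin{equation}\label{concrete}
\begin{cases}
du=v\,dt,\\[1mm]
\displaystyle dv=m\Big(\int_{\mathcal O}|\nabla u|^2dx\Big)\Delta u\,dt+\sigma\sum_{j=1}^d\partial_jv\circ dW_j,\\[3mm]
u(0)=u_0,\qquad v(0)=v_0,
\end{cases}
\end{equation}
where $\mathcal O=\mathbb T^d$ or $\R^d$, $d\ge1$, $\sigma\in\R$, $W$ is a standard Brownian motion in $\R^d$, and $\circ$ denotes Stratonovich integration. The function $m:[0,\infty)\to\R$ is the tension, and the classical choice is $m(s)=1+s$. The noise is a random gyroscopic force, so it does no work. With $M(s)=\int_0^sm$, the energy
\[
\|v\|_{L^2}^2+M\big(\|\nabla u\|_{L^2}^2\big)
\]
is formally conserved along every path.

For $\sigma=0$, the question whether large smooth data give global solutions goes back to the work of Bernstein \cite{Be} and Lions \cite{Li}. We show that, for every $\sigma\ne0$, the answer is positive with probability one.

\subsection{Main results}
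The main result is Theorem \ref{thm:main}, and Corollary \ref{cor:concrete} applies it to concrete equations. For \eqref{concrete} it reads as follows. Let $\sigma\neq0$, let $m$ be locally Lipschitz continuous, and assume that either $m\ge0$ or $M(s)\to+\infty$ as $s\to\infty$.

\medskip\noindent
{\bf Global well-posedness.} There is a unique global solution, and it conserves the energy, in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $(u_0,v_0)\in H^{3/2}\times H^{1/2}$;
\item $(u_0,v_0)\in H^1\times L^2$ and $m\in C^{1,1}_{\rm loc}([0,\infty))$.
\end{enumerate}
Uniqueness holds among all adapted solutions with continuous paths in $H^1\times L^2$.

\medskip\noindent
{\bf Conservation of regularity.} Let $r>0$. If the datum belongs to $H^{r+1}\times H^r$, then almost surely the solution is continuous in this space for all times. Otherwise, almost surely it never enters this space.

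\medskip\noindent
{\bf Stability.} If $m\in C^{1,1}_{\rm loc}$ and $M(s)\to+\infty$, the solution map is Lipschitz continuous from bounded subsets of $H^1\times L^2$ to $L^p(\Omega;C([0,T];H^1\times L^2))$, for all finite $p$ and $T$. This is false for $\sigma=0$, see Remark \ref{rmk:det}.

\medskip
The same statements hold on a closed manifold, for any finite family of smooth vector fields which spans every tangent space. They also hold for the Dirichlet problem in a bounded open set, with a nonlocal noise of the same order. Our constants degenerate as $\sigma\to0$, and we do not settle the deterministic problem.

\subsection{State of the art}
Without noise, and for strictly positive $m$, the equation is locally well posed in $H^{3/2}\times H^{1/2}$ \cite{AP}. Global solutions are known for analytic data \cite{Be,Po1,DS}, for quasi-analytic data \cite{Ni}, for data with large spectral gaps \cite{Ma,GG1}, for small data in the presence of dispersion \cite{GH}, and for a special tension which admits a second conservation law \cite{Po2}. Normal forms give long lifespans for small periodic data \cite{BH}. For $m(s)=1+s$, we know of no global existence theorem for all smooth data, and of no local well-posedness theorem for all data of finite energy.

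Global existence for large Sobolev data is available after adding a term which changes the energy balance. One possibility is a sufficiently strong damping $A^\gamma u_t$, see \cite{GG2} and its references. Another is a bending term $A^2u$, which makes the problem semilinear; the stochastic theory of such beams is developed in \cite{BMS}.

Several kinds of noise are known to act against blow-up in other equations. Strong linear multiplicative noise \cite{GV} and strong transport noise at high frequencies \cite{FGL} do so with high probability. Superlinear It\^o noise does so almost surely \cite{BMX}, but it does not conserve the energy. The result closest in spirit to ours is due to Debussche and Tsutsumi \cite{DT}. They proved that white noise dispersion gives global solutions of the one-dimensional quintic Schr\"odinger equation, which is semilinear.

\subsection{Main novelties and improvements}
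To our knowledge, Theorem \ref{thm:main} is the first global well-posedness result for large Sobolev data under a perturbation which conserves the Kirchhoff energy. It also reaches the energy space, and it needs no positive lower bound on $m$.

The It\^o form of \eqref{concrete} contains the term $\frac{\sigma^2}2\Delta v$. It looks like a strong damping, but in the evolution of $\|v\|_{H^r}^2$ it is cancelled by the quadratic variation. It survives in expressions which are linear in $v$, such as $\scal{\Delta u}{v}$, and these are exactly the terms which lose a derivative in energy estimates. We replace their time integrals by the increment of a corrector, a martingale and a harmless drift. This is the It\^o--Tanaka trick \cite{FGP}, which in this form is also the perturbed test function method \cite{PSV}. We use one corrector for each spectral block, at the scale of that block. Correctors of this kind were used for parabolic equations in \cite{DF} and for damped second order equations in \cite{AB}.

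The difficulty is the factor $m(\|\nabla u\|^2)$ in front of the bad term, whose time derivative is not controlled by the energy. As in the approximate energies of Colombini, De Giorgi and Spagnolo \cite{CDS}, we regularize it differently at each frequency. The new point is that a second corrector provides the regularization. At frequency $\lambda$, the tension is within $C/\lambda$ of an It\^o process with drift at most $C\lambda$ and diffusion coefficient at most $C$. The constant $C$ is deterministic and depends only on a bound for the energy norm. These bounds are exactly what is needed to close a linear estimate in every Sobolev space.

\subsection{Organization of the paper}
Section \ref{sec:not} fixes the notation. Section \ref{sec:abs} contains the hypotheses and a commutator lemma. In Section \ref{sec:IT} we construct the correctors and a modified energy. In Section \ref{sec:wp} we prove conservation of regularity, uniqueness and existence, and we treat the concrete equations.

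\section{Notation}\label{sec:not}
Let $H$ be a real separable Hilbert space and let $\Lambda\ge I$ be a self-adjoint operator on $H$. We set $H^\infty=\bigcap_nD(\Lambda^n)$. For $r\in\R$, $H^r$ is the completion of $H^\infty$ in the norm $\|w\|_r=\|\Lambda^rw\|_H$. The symbol $\scal\cdot\cdot$ denotes both the inner product of $H$ and the duality between $H^{-r}$ and $H^r$. We write
\[
\HH^r=H^{r+1}\times H^r,\qquad |(u,v)|_r^2=\|u\|_{r+1}^2+\|v\|_r^2.
\]
For $\lambda\ge1$ we use the spectral projections
\[
\Pi_\lambda=\mathbf 1_{[1,\lambda)}(\Lambda),\qquad P_\lambda=\Pi_{2\lambda}-\Pi_\lambda.
\]
Functions of $\Lambda$ act on pairs componentwise. The dyadic numbers are $1,2,4,\dots$.

A linear operator $Q:H^\infty\to H^\infty$ has \emph{order $l$} if $\|Qw\|_s\le C_s\|w\|_{s+l}$ for every $s\in\R$. It then extends to all the spaces $H^s$, and its adjoint has the same order. A family of operators has order $l$ \emph{uniformly} if the constants $C_s$ can be chosen for the whole family. Constants denoted by $C$ may change from line to line, and may always depend on the objects in \ref{H0}--\ref{H3} below.

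\section{Abstract reformulation of the equation}\label{sec:abs}
The following hypotheses are in force in the rest of the paper.
\begin{enumerate}[start=0,label=(H\arabic*)]
\item\label{H0} $H$ and $\Lambda$ are as in Section \ref{sec:not}. The process $W=(W_1,\dots,W_\ell)$ is a standard Brownian motion on a filtered probability space satisfying the usual conditions.
\item\label{H1} $A$ has order $2$ and is symmetric and nonnegative. With $S(u)=\scal{Au}u$, we have $\|u\|_1^2\le C(\|u\|_0^2+S(u))$ for $u\in H^1$.
\item\label{H2} $B_1,\dots,B_\ell$ have order $1$, are skew-symmetric, and satisfy
\[
N:=-\frac12\sum_{j=1}^\ell B_j^2=\Lambda^2-I.
\]
For every $r\in\R$, the operators $[\Lambda^r,B_j]$ and $[[\Lambda^r,B_j],B_j]$ have order $r$.
\item\label{H3} $m:[0,\infty)\to\R$ is locally Lipschitz continuous. Either $m\ge0$, or $M(s)=\int_0^sm$ tends to $+\infty$ as $s\to\infty$. In the second case we call $M$ \emph{coercive}.
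\end{enumerate}
In It\^o form, the equation for $X=(u,v)$ is
\begin{equation}\label{K}
du=v\,dt,\qquad dv=\big(-Nv-m(S(u))Au\big)dt+\sum_jB_jv\,dW_j.
\end{equation}
Its energy is $\mathcal E(u,v)=\|v\|_0^2+M(S(u))$. Initial data are deterministic.

\begin{defn}
Let $\tau$ be a bounded stopping time. A \emph{solution} of \eqref{K} on $[0,\tau]$ is an adapted process with continuous paths in $\HH^0$ which almost surely satisfies the integral form of \eqref{K} on $[0,\tau]$. The first equation is understood in $H^0$ and the second in $H^{-2}$. A \emph{global solution} is a process which is a solution on $[0,T]$ for every $T>0$.
\end{defn}

We shall also use the projected equation
\begin{equation}\label{KPi}
du=v\,dt,\qquad dv=\Pi\Big[\big(-Nv-m(S(u))Au\big)dt+\sum_jB_jv\,dW_j\Big],\qquad \Pi X=X.
\end{equation}
Here and below, $\Pi$ is either the identity or one of the projections $\Pi_n$.

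\begin{rmk}\label{rmk:bound}
Let $M$ be coercive. Suppose that $\dot u=v$, that $|X(0)|_0\le\Theta_0$, and that $\mathcal E(X(t))\le\mathcal E(X(0))$ on $[0,T]$. Then $\|v\|_0$ and $S(u)$ are bounded, and hence so is $\|u\|_0$. By \ref{H1}, $|X(t)|_0\le\Theta$ on $[0,T]$, where $\Theta$ depends only on $\Theta_0$ and $T$.
\end{rmk}

\subsection{Functional properties of the operators}
Given $r\in\R$, we fix an integer $k\ge1$ with $2k\ge r+2$ and set
\begin{equation}\label{defa}
J=(I+\eps\Lambda^2)^{-1},\qquad a=\Lambda^rJ^k,\qquad \eps\in(0,1].
\end{equation}
For fixed $\eps$, the operator $a$ has order $-2$. As $\eps\downarrow0$, $|aX|_0$ increases to $|X|_r\in[0,\infty]$. The cancellation in part (ii) below is standard for transport noise, see for instance \cite{CFH}.

\begin{lemma}\label{lem:comm}
The following statements hold uniformly in $\eps$.
\begin{enumerate}[label=\rm(\roman*)]
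\item If $Q$ has order $l$, then $aQa^{-1}$ has order $l$.
\item For $w\in H^0$ and $B\in\{B_1,\dots,B_\ell\}$,
\[
|\scal{aBw}{aw}|+\big|\|aBw\|_0^2+\scal{aB^2w}{aw}\big|\le C\|aw\|_0^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We allow $Q$ to depend on $\eps$, with order $l$ uniformly. Conjugation by $\Lambda^r$ preserves this property. The norm $\|J^{-1}w\|_s$ is equivalent to $\|w\|_s+\eps\|w\|_{s+2}$, with absolute constants. Hence $J^{-1}Q^*J$ has order $l$ uniformly, and so does its adjoint $JQJ^{-1}$. We iterate this $k$ times.

(ii) We claim that
\begin{equation}\label{DD}
[a,B]=Da,\qquad [[a,B],B]=D'a,
\end{equation}
where $D$ and $D'$ have order $0$ uniformly. With $\Lambda^r$ in place of $a$, this is \ref{H2}. With $J$ in place of $a$, it holds for
\[
D=-\eps J[\Lambda^2,B],\qquad D'=2D^2-\eps J[[\Lambda^2,B],B],
\]
because $\eps J$ has order $-2$ uniformly. If $a_1$ and $a_2$ satisfy \eqref{DD}, the Leibniz rule shows that $a_1a_2$ satisfies it with
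\[
D=D_1+a_1D_2a_1^{-1},\qquad D'=D_1'+2D_1a_1D_2a_1^{-1}+a_1D_2'a_1^{-1}.
\]
The claim now follows from the proof of (i). Since $B$ is skew-symmetric, for $w\in H^\infty$ we have
\begin{align*}
\scal{aBw}{aw}&=\scal{[a,B]w}{aw},\\
\|aBw\|_0^2+\scal{aB^2w}{aw}&=\|[a,B]w\|_0^2+\scal{[[a,B],B]w}{aw}.
\end{align*}
We conclude by \eqref{DD} and by density.
\end{proof}

\section{The It\^o--Tanaka trick}\label{sec:IT}
In this section $T>0$ and a stopping time $\tau\le T$ are fixed. All identities and inequalities between processes are meant on $[0,\tau]$, and all integrands are progressively measurable. The bounds $\xi,\zeta,R,\rho$ below are nonnegative continuous adapted processes.

Let $\mathcal L$ be the Kolmogorov operator of $dw=\sum_jB_jw\circ dW_j$. For fixed $y$, the equation $\psi-\mathcal L\psi=\scal y\cdot$ has the explicit solution $\psi(w)=\scal y{\Lambda^{-2}w}$. Both of our correctors are spectral localizations of this function.

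\subsection{Time regularity of the tension}

\begin{defn}\label{def:classes}
\begin{enumerate}[label=(\roman*)]
\item A continuous adapted $H^{-1}$-valued process $y$ is \emph{slow with size $\xi$} if $dy=\dot y\,dt$ in $H^{-2}$ and $\|y\|_{-1}+\|\dot y\|_{-2}\le\xi$.
\item A continuous adapted $H^0$-valued process $w$ is \emph{fast with size $\zeta$} if, in $H^{-2}$,
\[
dw=(-\Lambda^2w+F)dt+\sum_jG_j\,dW_j,\qquad \|w\|_0+\|F\|_{-1}+\sum_j\|G_j\|_{-1}\le\zeta.
\]
\item A continuous adapted real process $\phi$ is \emph{tame with gauge $R$} if $|\phi|\le R$ and, for every dyadic $\lambda$, there is a real It\^o process $\phi^\lambda$ such that
\[
d\phi^\lambda=b^\lambda dt+\beta^\lambda\cdot dW,\qquad
|\phi-\phi^\lambda|\le\frac R\lambda,\qquad |b^\lambda|\le\lambda R,\qquad |\beta^\lambda|\le R.
\]
\end{enumerate}
\end{defn}

Note that $|\phi^\lambda|\le2R$.

\begin{lemma}\label{lem:alg}
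Let $\phi_1,\phi_2$ be tame with gauges $R_1,R_2$. Then $\phi_1\phi_2$ is tame with gauge $5R_1R_2$. If $R_1,R_2$ are constants and $\Phi:\R^2\to\R$ is bounded and Lipschitz continuous, then $\Phi(\phi_1,\phi_2)$ is tame with a constant gauge depending only on $\Phi,R_1,R_2$.
\end{lemma}

\begin{proof}
For the product, apply It\^o's formula to $\phi_1^\lambda\phi_2^\lambda$. For the composition, let $\Phi_\lambda$ be a mollification of $\Phi$ at scale $1/\lambda$, so that
\[
|\Phi-\Phi_\lambda|\le C/\lambda,\qquad |D\Phi_\lambda|\le C,\qquad |D^2\Phi_\lambda|\le C\lambda.
\]
Then $\Phi_\lambda(\phi_1^\lambda,\phi_2^\lambda)$ is within $C/\lambda$ of $\Phi(\phi_1,\phi_2)$. By It\^o's formula, its drift is bounded by $C\lambda$ and its diffusion coefficient by $C$.
\end{proof}

\begin{lemma}\label{lem:quad}
For $i=1,2$, let $(u_i,v_i)$ be continuous and adapted in $\HH^0$, with $\dot u_i=v_i$. Suppose that $v_i$ is fast with size $\zeta_i$ and that $\|u_i\|_1\le\zeta_i$. Then $\phi=\scal{Au_1}{u_2}$ is tame with gauge $C\zeta_1\zeta_2$.
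\end{lemma}

\begin{proof}
Let $F_i$ and $G_{i,j}$ be the coefficients of $v_i$. Set $Q_\lambda=(I-\Pi_\lambda)\Lambda^{-2}$ and
\[
\phi^\lambda=\phi+\scal{Au_1}{Q_\lambda v_2}+\scal{Au_2}{Q_\lambda v_1}.
\]
We have $\|Au_i\|_{-1}\le C\zeta_i$ and $\|Q_\lambda v_i\|_1\le\zeta_i/\lambda$. Hence $|\phi|\le C\zeta_1\zeta_2$ and $|\phi-\phi^\lambda|\le C\zeta_1\zeta_2/\lambda$. Writing $i'=3-i$, we claim that
\begin{equation}\label{dphi}
\begin{split}
d\phi^\lambda={}&\sum_{i=1}^2\Big(\scal{Au_i}{\Pi_\lambda v_{i'}}+\scal{Av_i}{Q_\lambda v_{i'}}+\scal{Au_i}{Q_\lambda F_{i'}}\Big)dt\\
&+\sum_{i=1}^2\sum_j\scal{Au_i}{Q_\lambda G_{i',j}}dW_j.
\end{split}
\end{equation}
First replace $u_i,v_i,F_i,G_{i,j}$ by their images under $\Pi_n$, which satisfy the same equations. Then $\dot\phi=\sum_i\scal{Au_i}{v_{i'}}$, and \eqref{dphi} follows from the product rule and from $Q_\lambda\Lambda^2=I-\Pi_\lambda$.

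The first pairing in \eqref{dphi} is bounded by $C\lambda\zeta_1\zeta_2$. The other three are bounded by $C\zeta_1\zeta_2$, since $\|Q_\lambda w\|_{s+2}\le\|w\|_s$. These bounds do not depend on $n$, and each pairing converges as $n\to\infty$. Dominated convergence, for Lebesgue and for stochastic integrals, gives \eqref{dphi} with the same bounds.
\end{proof}

\begin{prop}\label{prop:tension}
Let $\Theta>0$. There is a constant $R=R(\Theta)$, independent of $\Pi$ and $\tau$, with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item If $X=(u,v)$ solves \eqref{KPi} and $|X|_0\le\Theta$, then $c=m(S(u))$ is tame with gauge $R$.
\item Let $m\in C^{1,1}_{\rm loc}$. If $X$ and $\bar X$ solve \eqref{K} and $|X|_0,|\bar X|_0\le\Theta$, then $m(S(u))-m(S(\bar u))$ is tame with gauge $R|X-\bar X|_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The process $v$ is fast with constant size, with $F=v-c\Pi Au$ and $G_j=\Pi B_jv$. By Lemma \ref{lem:quad}, $S(u)$ is tame with constant gauge. It takes values in a compact interval determined by $\Theta$. We extend $m$ from this interval to a bounded Lipschitz function and apply Lemma \ref{lem:alg}.

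(ii) Put $Y=(y,w)=X-\bar X$ and $\bar c=m(S(\bar u))$. Then $|c-\bar c|\le C\|y\|_1$. Hence $w$ is fast with size $C|Y|_0$, with coefficients
\[
F=w-cAy-(c-\bar c)A\bar u,\qquad G_j=B_jw.
\]
By Lemma \ref{lem:quad}, $S(u)-S(\bar u)=\scal{A(u+\bar u)}y$ is tame with gauge $C|Y|_0$. Moreover,
\[
c-\bar c=\Phi(S(u),S(\bar u))\big(S(u)-S(\bar u)\big),\qquad \Phi(s,\bar s)=\int_0^1m'(\bar s+\theta(s-\bar s))d\theta.
\]
The function $\Phi$ is locally Lipschitz continuous, so Lemma \ref{lem:alg} applies as before.
\end{proof}

\subsection{The It\^o--Tanaka formula}
The pairing $\scal yw$ of a slow and a fast process is not controlled by their sizes, since one derivative is missing. Its time integral is controlled, even against a tame weight.

\begin{thm}\label{thm:IT}
Let $y$ be slow with size $\xi$, let $w$ be fast with size $\zeta$, and let $\phi$ be tame with gauge $R$. Suppose that $w$ has continuous paths in $H^1$. For every dyadic $K$ there are a continuous adapted process $\Psi$ and integrands $h,\gamma$ such that
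\[
\phi\scal yw\,dt+d\Psi=h\,dt+\gamma\cdot dW
\]
and
\[
|\Psi|\le\frac2KR\xi\zeta,\qquad |h|\le(K+6)R\xi\zeta,\qquad |\gamma|\le3R\xi\zeta.
\]
\end{thm}

\begin{proof}
For dyadic $\lambda$ set
\[
\alpha_\lambda=\big(\|P_\lambda y\|_{-1}+\|P_\lambda\dot y\|_{-2}\big)\Big(\|P_\lambda w\|_0+\|P_\lambda F\|_{-1}+\sum_j\|P_\lambda G_j\|_{-1}\Big).
\]
By orthogonality and the Cauchy--Schwarz inequality, $\sum_\lambda\alpha_\lambda\le\xi\zeta$. The process $\psi_\lambda=\scal{P_\lambda y}{\Lambda^{-2}w}$ satisfies
\[
d\psi_\lambda=\big(-\scal{P_\lambda y}w+e_\lambda\big)dt+\nu_\lambda\cdot dW,
\]
where
\[
e_\lambda=\scal{P_\lambda\dot y}{\Lambda^{-2}w}+\scal{P_\lambda y}{\Lambda^{-2}F},\qquad \nu_{\lambda,j}=\scal{P_\lambda y}{\Lambda^{-2}G_j}.
\]
Since $\lambda\le\Lambda\le2\lambda$ on the range of $P_\lambda$,
\[
|\psi_\lambda|\le\frac{\alpha_\lambda}\lambda,\qquad |\scal{P_\lambda y}w|\le2\lambda\alpha_\lambda,\qquad |e_\lambda|\le\alpha_\lambda,\qquad |\nu_\lambda|\le\alpha_\lambda.
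\]
We multiply $\psi_\lambda$ by the approximation $\phi^\lambda$ with the same index. The product rule gives
\begin{equation}\label{block}
\phi\scal{P_\lambda y}w\,dt+d(\phi^\lambda\psi_\lambda)=h_\lambda dt+\gamma_\lambda\cdot dW,
\end{equation}
with
\begin{align*}
h_\lambda&=(\phi-\phi^\lambda)\scal{P_\lambda y}w+\phi^\lambda e_\lambda+b^\lambda\psi_\lambda+\beta^\lambda\cdot\nu_\lambda,\\
\gamma_\lambda&=\phi^\lambda\nu_\lambda+\psi_\lambda\beta^\lambda.
\end{align*}
Definition \ref{def:classes}(iii) yields
\[
|\phi^\lambda\psi_\lambda|\le\frac{2R\alpha_\lambda}\lambda,\qquad |h_\lambda|\le6R\alpha_\lambda,\qquad |\gamma_\lambda|\le3R\alpha_\lambda.
\]
Now sum \eqref{block} over $\lambda\ge K$. The series $\Psi=\sum_{\lambda\ge K}\phi^\lambda\psi_\lambda$ converges uniformly in time. The integrals converge by dominated convergence; on the left-hand side we use that $w$ is continuous in $H^1$. We set
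\[
h=\phi\scal{\Pi_Ky}w+\sum_{\lambda\ge K}h_\lambda,\qquad \gamma=\sum_{\lambda\ge K}\gamma_\lambda.
\]
Since $|\phi\scal{\Pi_Ky}w|\le KR\xi\zeta$, the proof is complete.
\end{proof}

\subsection{The modified energy}
Let $Y=(y,w)$ be a continuous adapted process in $\HH^0$, with $\Pi Y=Y$ and $Y(0)$ deterministic, which solves
\begin{equation}\label{lin}
dy=w\,dt,\qquad dw=\Pi\Big[(-Nw-cAy+\phi z+f)dt+\sum_j(B_jw+g_j)dW_j\Big].
\end{equation}
Here $c$ and $\phi$ are tame, $z$ is slow, and $f,g_j$ take values in $H^{-1}$. The term $\phi z$ will be used for differences of solutions, and $f,g_j$ for error terms.

\begin{prop}\label{prop:energy}
Let $r\in\R$, let $a$ be as in \eqref{defa}, and let $R\ge1$ and $\delta\in(0,1)$ be constants. Suppose that $c$ has gauge $R$, that $\phi$ has gauge $R\rho$, that $az$ has size $R$, and that
\[
|aY|_0\le\rho,\qquad \|af\|_0+\sum_j\|ag_j\|_1\le R\rho.
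\]
Then there are a continuous adapted process $\Psi$ and integrands $h,\gamma$ such that
\begin{equation}\label{mod}
d\big(|aY|_0^2+\Psi\big)=h\,dt+\gamma\cdot dW,\qquad |\Psi|\le\delta\rho^2,\quad h\le C\rho^2,\quad |\gamma|\le C\rho^2.
\end{equation}
If $\Pi=I$, then also $|h|\le C\rho^2$. The constant $C$ depends on $r,R,\delta$, but not on $\eps$, $\Pi$ or $\tau$.
\end{prop}

\begin{proof}
Since $a$ has order $-2$, the processes $a\Lambda y$ and $aw$ are It\^o processes in $H^0$, and $aw$ is continuous in $H^2$. It\^o's formula and the identity $\Pi w=w$ give
\begin{equation}\label{ito}
d|aY|_0^2=2\Big(\scal{a\Lambda^2y}{aw}-c\scal{aAy}{aw}+\phi\scal{az}{aw}\Big)dt+h_0\,dt+\gamma_0\cdot dW,
\end{equation}
where $\gamma_{0,j}=2\scal{a(B_jw+g_j)}{aw}$ and
\[
h_0=2\scal{af}{aw}+\sum_j\Big(\scal{aB_j^2w}{aw}+\|\Pi a(B_jw+g_j)\|_0^2\Big).
\]
By Lemma \ref{lem:comm}(i), $|\scal{aB_jw}{ag_j}|\le\|aB_jw\|_{-1}\|ag_j\|_1\le C\rho^2$. Lemma \ref{lem:comm}(ii) then shows that $|\gamma_0|\le C\rho^2$, and that $|h_0|\le C\rho^2$ when $\Pi=I$. A projection can only decrease $h_0$, so $h_0\le C\rho^2$ in all cases.

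It remains to treat the three pairings in \eqref{ito}. By Lemma \ref{lem:comm}(i), $a\Lambda^2y$ and $aAy$ are slow with size $C\rho$. For the same reason $aw$ is fast with size $C\rho$, with coefficients
\[
F=aw+\Pi a(-cAy+\phi z+f),\qquad G_j=\Pi a(B_jw+g_j).
\]
We apply Theorem \ref{thm:IT} with the weights $1$, $c$ and $\phi$. In each case, the product of the gauge and the two sizes is at most $C\rho^2$. Adding the three identities, with their coefficients, gives \eqref{mod} with $|\Psi|\le C\rho^2/K$. We choose $K\ge C/\delta$.
\end{proof}

\begin{coro}\label{cor:moment}
Suppose in addition that $Y$ is continuous in $\HH^r$. Let $\rho^2=|Y|_r^2+\eta^2$, where $\eta\ge0$ is a constant. Assume that the hypotheses of Proposition \ref{prop:energy} hold with $\Lambda^r$ in place of $a$. Then, for every $p\in[1,\infty)$,
\[
\E\sup_{t\le\tau}|Y(t)|_r^p\le C\big(|Y(0)|_r+\eta\big)^p,\qquad C=C(r,R,p,T).
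\]
\end{coro}

\begin{proof}
The operator $J^k$ is a contraction in every $H^s$, so the hypotheses hold for every $\eps$. By localization and Fatou's lemma we may assume that $\rho$ is bounded. With $\delta=\frac12$, \eqref{mod} gives
\[
|aY(t)|_0^2+\eta^2\le\tfrac32\rho(0)^2+\tfrac12\rho(t)^2+C\int_0^t\rho^2ds+\int_0^t\gamma\cdot dW.
\]
Fix $q\ge2$ and set $\Gamma(t)=\|\sup_{s\le t\wedge\tau}\rho(s)^2\|_{L^q(\Omega)}$. We take the supremum in time and use the Burkholder--Davis--Gundy and Minkowski inequalities. Then we let $\eps\downarrow0$ on the left-hand side, by monotone convergence. This yields
\[
\Gamma(t)\le\tfrac32\rho(0)^2+\tfrac12\Gamma(t)+C\Big(\int_0^t\Gamma(s)^2ds\Big)^{1/2}.
\]
Gronwall's lemma for $\Gamma^2$ gives $\Gamma(T)\le C\rho(0)^2$.
\end{proof}

\section{Well-posedness}\label{sec:wp}

\subsection{Conservation of regularity}

\begin{thm}\label{thm:reg}
Let $X$ solve \eqref{K} on $[0,\tau]$, with $\tau\le T$, $X(0)=X_0$ and $|X|_0\le\Theta$. Let $r>0$.
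\begin{enumerate}[label=\rm(\roman*)]
\item If $X_0\in\HH^r$, then $X$ has continuous paths in $\HH^r$ almost surely. For every $p\in[1,\infty)$,
\begin{equation}\label{reg}
\E\sup_{t\le\tau}|X(t)|_r^p\le C|X_0|_r^p,\qquad C=C(r,\Theta,p,T).
\end{equation}
\item If $X_0\notin\HH^r$, then almost surely $X(t)\notin\HH^r$ for all $t\le\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:tension}(i), Proposition \ref{prop:energy} applies to $Y=X$, with $\Pi=I$, $c=m(S(u))$, $\rho=|aX|_0$, and with $\phi,z,f,g_j$ equal to zero. Take $\delta=\frac12$ and set $Z=\rho^2+\Psi$. Then $\frac12\rho^2\le Z\le\frac32\rho^2$ and
\[
dZ=Z\big(\tilde h\,dt+\tilde\gamma\cdot dW\big),\qquad |\tilde h|+|\tilde\gamma|\le C,
\]
where $\tilde h$ and $\tilde\gamma$ are set to zero on $\{Z=0\}$. Thus $Z$ equals $Z(0)$ times a stochastic exponential with bounded coefficients. Uniformly in $\eps$, we obtain
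\[
\E\sup_{t\le\tau}|aX(t)|_0^p\le C|aX_0|_0^p,\qquad \E\sup_{t\le\tau}|aX(t)|_0^{-1}\le C|aX_0|_0^{-1},
\]
the second bound provided that $X_0\ne0$. Letting $\eps\downarrow0$ proves \eqref{reg} and (ii).

It remains to prove continuity in (i). Almost every path is bounded in $\HH^r$ and continuous in $\HH^0$, hence weakly continuous in $\HH^r$. So it suffices to show that $|X|_r$ is continuous. We use \eqref{mod} with an arbitrary $\delta$, and set
\[
I_\eps(t)=\int_0^{t\wedge\tau}h\,ds+\int_0^{t\wedge\tau}\gamma\cdot dW.
\]
By \eqref{reg}, $\E|I_\eps(t)-I_\eps(s)|^8\le C_\delta|t-s|^4$ uniformly in $\eps$. By Kolmogorov's criterion and Fatou's lemma, the lower limit $V_\delta$ of the $C^{1/4}$ seminorms of $I_{1/n}$ is finite almost surely. Therefore, for $s,t\le\tau$,
\[
\big||X(t)|_r^2-|X(s)|_r^2\big|\le V_\delta|t-s|^{1/4}+2\delta\sup_{[0,\tau]}|X|_r^2.
\]
Taking a sequence $\delta\to0$ proves the continuity.
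\end{proof}

\subsection{Pathwise uniqueness}

\begin{prop}\label{prop:stab}
Let $X$ and $\bar X$ solve \eqref{K} on $[0,\tau]$, with $\tau\le T$ and with data $X_0,\bar X_0$. Let $p\in[1,\infty)$. The following estimates hold with $C=C(\Theta,p,T)$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $|X|_{1/2},|\bar X|_{1/2}\le\Theta$, then
\[
\E\sup_{t\le\tau}|X(t)-\bar X(t)|_{-1/2}^p\le C|X_0-\bar X_0|_{-1/2}^p.
\]
\item If $m\in C^{1,1}_{\rm loc}$ and $|X|_0,|\bar X|_0\le\Theta$, then
\[
\E\sup_{t\le\tau}|X(t)-\bar X(t)|_0^p\le C|X_0-\bar X_0|_0^p.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $c=m(S(u))$ and $\bar c=m(S(\bar u))$. The difference $Y=(y,w)=X-\bar X$ satisfies $dy=w\,dt$ and
\[
dw=\big(-Nw-cAy-(c-\bar c)A\bar u\big)dt+\sum_jB_jw\,dW_j.
\]
In both cases $c$ is tame with constant gauge, by Proposition \ref{prop:tension}(i).

In case (a), take $f=-(c-\bar c)A\bar u$ in \eqref{lin}, and let $\phi,z,g_j$ vanish. We have
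\[
|c-\bar c|\le C|\scal{A(u+\bar u)}y|\le C\|y\|_{1/2},\qquad \|A\bar u\|_{-1/2}\le C.
\]
Hence $\|f\|_{-1/2}\le C|Y|_{-1/2}$, and Corollary \ref{cor:moment} applies with $r=-\frac12$ and $\eta=0$.

In case (b), take $\phi=c-\bar c$ and $z=-A\bar u$, and let $f,g_j$ vanish. The process $z$ is slow with constant size, because $\dot z=-A\bar v$. By Proposition \ref{prop:tension}(ii), $\phi$ is tame with gauge $C|Y|_0$. Corollary \ref{cor:moment} applies with $r=0$ and $\eta=0$.
\end{proof}

\begin{coro}\label{cor:uniq}
Assume that $X_0\in\HH^{1/2}$, or that $X_0\in\HH^0$ and $m\in C^{1,1}_{\rm loc}$. Then any two solutions of \eqref{K} on $[0,\tau]$ with datum $X_0$ are indistinguishable.
\end{coro}

\begin{proof}
Stop when one of the two $\HH^0$ norms reaches a level $\Theta>|X_0|_0$. In the second case, apply Proposition \ref{prop:stab}(b). In the first case, both stopped solutions are continuous in $\HH^{1/2}$ by Theorem \ref{thm:reg}. We stop again when one of the $\HH^{1/2}$ norms reaches a large level, and apply Proposition \ref{prop:stab}(a). Finally we let the levels tend to infinity.
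\end{proof}

\subsection{The approximating process}

\begin{prop}\label{prop:smooth}
Let $M$ be coercive and let $X_0\in\HH^3$. Then \eqref{K} has a global solution with datum $X_0$. It is adapted to the augmented filtration of $W$ and conserves $\mathcal E$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:uniq}, it suffices to work on a fixed interval $[0,T]$. On the Hilbert space $\Pi_n\HH^0$, the coefficients of \eqref{KPi} with $\Pi=\Pi_n$ are Lipschitz continuous on bounded sets. Let $X_n=(u_n,v_n)$ be the maximal solution with datum $\Pi_nX_0$. By It\^o's formula,
\[
d\mathcal E(X_n)=-\sum_j\|(I-\Pi_n)B_jv_n\|_0^2\,dt.
\]
By Remark \ref{rmk:bound}, $X_n$ exists on $[0,T]$, and $|X_n|_0\le\Theta$ with $\Theta$ independent of $n$. Hence the processes $c_n=m(S(u_n))$ are tame with a common constant gauge. Corollary \ref{cor:moment} gives
\begin{equation}\label{unif}
\sup_n\E\sup_{t\le T}|X_n(t)|_3^2\le C.
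\end{equation}

Let $n'>n$ and $\Theta'>|X_0|_3$, and set $\tau=T\wedge\inf\{t:|X_n(t)|_3\ge\Theta'\}$. The difference $Y=X_{n'}-X_n$ solves \eqref{lin} with $\Pi=\Pi_{n'}$, $c=c_{n'}$, $\phi=0$, $z=0$ and
\[
f=-(c_{n'}-c_n)Au_n-c_n(I-\Pi_n)Au_n,\qquad g_j=(I-\Pi_n)B_jv_n.
\]
On $[0,\tau]$ we have
\[
\|f\|_0+\sum_j\|g_j\|_1\le C_{\Theta'}\big(|Y|_0+n^{-1}\big).
\]
Moreover $|Y(0)|_0\le n^{-3}|X_0|_3$. Corollary \ref{cor:moment} with $r=0$ and $\eta=1/n$, together with \eqref{unif}, gives
\[
\E\sup_{t\le\tau}|Y(t)|_0^2\le C_{\Theta'}n^{-2},\qquad \mathbb P(\tau<T)\le C(\Theta')^{-2}.
\]
Thus $(X_n)$ converges in probability in $C([0,T];\HH^0)$ to a process $X=(u,v)$, with $|X|_0\le\Theta$.

The drifts of $v_n$ converge in $L^1(0,T;H^{-2})$, and the diffusion coefficients converge in $L^2(0,T;H^{-1})$, both in probability. So $X$ solves \eqref{K}. By Theorem \ref{thm:reg} it is continuous in $\HH^3$, and we may apply It\^o's formula in $H^0$. Since $\scal{B_jv}v=0$ and $\sum_j\|B_jv\|_0^2=2\scal{Nv}v$, we obtain
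\[
d\|v\|_0^2=-2m(S(u))\scal{Au}v\,dt=-dM(S(u)).\qedhere
\]
\end{proof}

\subsection{Global existence}

\begin{thm}\label{thm:main}
Assume \ref{H0}--\ref{H3} and one of the following conditions:
\begin{enumerate}[label=\rm(\alph*)]
\item $X_0\in\HH^{1/2}$;
\item $X_0\in\HH^0$ and $m\in C^{1,1}_{\rm loc}([0,\infty))$.
\end{enumerate}
Then \eqref{K} has a pathwise unique global solution $X$ with datum $X_0$. It is adapted to the augmented filtration of $W$, and almost surely $\mathcal E(X(t))=\mathcal E(X_0)$ for all $t\ge0$.

For every $r>0$, almost surely, $X\in C([0,\infty);\HH^r)$ if $X_0\in\HH^r$, and $X(t)\notin\HH^r$ for all $t\ge0$ otherwise.

Suppose also that $M$ is coercive and that $|X_0|_0\le\Theta_0$. Then, for $p\in[1,\infty)$ and $T>0$,
\begin{equation}\label{final1}
\E\sup_{t\le T}|X(t)|_r^p\le C(r,\Theta_0,p,T)\,|X_0|_r^p.
\end{equation}
If moreover {\rm(b)} holds and $\bar X$ is the solution with datum $\bar X_0$, where $|\bar X_0|_0\le\Theta_0$, then
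\begin{equation}\label{final2}
\E\sup_{t\le T}|X(t)-\bar X(t)|_0^p\le C(\Theta_0,p,T)\,|X_0-\bar X_0|_0^p.
\end{equation}
\end{thm}

\begin{proof}
Uniqueness is Corollary \ref{cor:uniq}. The statement on regularity holds for any global solution, by Theorem \ref{thm:reg} and localization.

\emph{Step 1: coercive $M$.} Fix $T$, and let $X^n$ be the solution with datum $\Pi_nX_0$ given by Proposition \ref{prop:smooth}. By Remark \ref{rmk:bound}, $|X^n|_0\le\Theta$ on $[0,T]$, uniformly in $n$. We claim that $(X^n)$ is a Cauchy sequence in probability in $C([0,T];\HH^0)$.

In case (b), this follows from Proposition \ref{prop:stab}(b). In case (a), let $\Theta'>|X_0|_{1/2}$, and stop when $|X^n|_{1/2}$ or $|X^{n'}|_{1/2}$ reaches $\Theta'$. By \eqref{reg}, this happens before $T$ with probability at most $C(\Theta')^{-2}$. Up to that time we use Proposition \ref{prop:stab}(a) and the inequality $|Y|_0^2\le|Y|_{-1/2}|Y|_{1/2}$. This proves the claim.

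As in the proof of Proposition \ref{prop:smooth}, the limit $X$ solves \eqref{K}. It conserves the energy, because $\mathcal E$ is continuous on $\HH^0$. Estimates \eqref{final1} and \eqref{final2} follow from Remark \ref{rmk:bound}, Theorem \ref{thm:reg} and Proposition \ref{prop:stab}(b), with $\tau=T$.

\emph{Step 2: $m\ge0$.} Write $X_0=(u_0,v_0)$. For integers $n>S(u_0)$, set $m_n(s)=m(s)+((s-n)^+)^2$. This function is nonnegative, has a coercive primitive, and is $C^{1,1}_{\rm loc}$ if $m$ is. Let $(u,v)$ be the global solution with tension $m_n$ given by Step 1, and write $S=S(u)$.

Conservation of energy gives $\|v\|_0^2\le\mathcal E(X_0)$. Since $A\ge0$, the Cauchy--Schwarz inequality gives $\|Au\|_{-1}\le C\sqrt S$. Formula \eqref{dphi} with $\lambda=1$ reads
\begin{align*}
d\big(S+2\scal{Au}{\Lambda^{-2}v}\big)
={}&2\Big(\scal{Av}{\Lambda^{-2}v}+\scal{Au}{\Lambda^{-2}v}-m_n(S)\|Au\|_{-1}^2\Big)dt\\
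&+2\sum_j\scal{Au}{\Lambda^{-2}B_jv}dW_j.
\end{align*}
The corrector and the diffusion coefficient are bounded by $C\sqrt S$, and the drift is at most $C(1+\sqrt S)$, with $C$ independent of $n$. The number $s_n=\E\sup_{t\le T}S$ is finite by Remark \ref{rmk:bound}. The Burkholder--Davis--Gundy inequality gives $s_n\le C_T(1+\sqrt{s_n})$, so $(s_n)$ is bounded.

Let $\tau_n$ be the first time at which $S$ reaches $n$. Then $\mathbb P(\tau_n\le T)\le C_T/n$. Up to $\tau_n$, the process solves \eqref{K} with the original $m$ and conserves $\mathcal E$. By Corollary \ref{cor:uniq}, these stopped solutions extend one another and $(\tau_n)$ is nondecreasing. Hence $\tau_n\to\infty$ almost surely, and they define a global solution.
\end{proof}

We now return to the concrete equations.

\begin{coro}\label{cor:concrete}
Let $m$ satisfy \ref{H3}, and let $H=L^2(\mathcal O)$ and $A=-\Delta$. Theorem \ref{thm:main} applies in each of the following cases.
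\begin{enumerate}[label=\rm(\arabic*)]
\item $\mathcal O=\mathbb T^d$ or $\R^d$, and $B_j=\sigma\partial_j$ for $j=1,\dots,d$, with $\sigma\ne0$. This is equation \eqref{concrete}.
\item $\mathcal O$ is a closed Riemannian manifold and $B_j=V_j+\frac12\operatorname{div}V_j$, where the smooth vector fields $V_1,\dots,V_\ell$ span every tangent space.
\item $\mathcal O\subset\R^d$ is a bounded open set and $A$ is the Dirichlet Laplacian, with orthonormal eigenfunctions $e_k$ and eigenvalues $\mu_1\le\mu_2\le\cdots$. There is one Brownian motion, $\sigma\neq0$, and
\[
B_1e_{2k-1}=\sigma\sqrt{\mu_{2k}}\,e_{2k},\qquad B_1e_{2k}=-\sigma\sqrt{\mu_{2k}}\,e_{2k-1},\qquad k\ge1.
\]
\end{enumerate}
In cases {\rm(1)} and {\rm(2)}, $H^r$ is the usual Sobolev space. In case {\rm(3)}, $H^r=D(A^{r/2})$ for $r\ge0$, so that $\HH^0=H^1_0(\mathcal O)\times L^2(\mathcal O)$.
\end{coro}

\begin{proof}
In each case the operators $B_j$ are skew-symmetric, and we set $\Lambda=(I+N)^{1/2}$.

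In case (1), $\Lambda^2=I-\frac{\sigma^2}2\Delta$ and all the commutators in \ref{H2} vanish.

In case (2), $I+N$ is a strictly positive self-adjoint elliptic differential operator of second order. By Seeley's theorem \cite{Se}, $\Lambda^r$ is an invertible elliptic pseudodifferential operator of order $r$ for every real $r$. This identifies $H^r$ with the Sobolev space. The commutator of a scalar pseudodifferential operator of order $r$ with a first order differential operator has order $r$. Using this fact twice gives \ref{H2}.

In case (3), $\Lambda^2$ equals $1+\sigma^2\mu_{2k}/2$ on the span of $e_{2k-1}$ and $e_{2k}$, so $\Lambda$ commutes with $B_1$. Comparison with an inner and an outer cube shows that $\mu_k$ lies between two positive multiples of $k^{2/d}$. Hence $\mu_{2k}\le C\mu_{2k-1}$, and $\Lambda^2$ and $A$ define the same scale of spaces.

In all three cases, \ref{H1} follows from the identification of the spaces $H^r$.
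\end{proof}

\begin{rmk}\label{rmk:det}
Estimate \eqref{final2} fails without noise, even for analytic data. Take $\mathcal O=\mathbb T^d$ and $m(s)=1+s$. Let $x_\alpha$ solve $x''+x+x^3=0$ with $x(0)=\alpha>0$ and $x'(0)=0$. If $-\Delta e=\mu e$, $\mu\ge1$ and $\|e\|_{L^2}=1$, then
\[
u_\alpha(t)=\mu^{-1/2}x_\alpha(\sqrt\mu\,t)\,e
\]
solves \eqref{concrete} with $\sigma=0$. The period of $x_\alpha$ is continuous and strictly decreasing in $\alpha$. So, for $\alpha\ne1$ close to $1$, there is $s>0$ with $x_1(s)=1$ and $x_\alpha(s)\le0$. The data of $u_1$ and $u_\alpha$ are at distance $O(|1-\alpha|)$ in $H^1\times L^2$, uniformly in $\mu$. However, $\|\nabla(u_1-u_\alpha)\|_{L^2}\ge1$ at time $s/\sqrt\mu$, which tends to zero as $\mu\to\infty$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AB} D.~Addona and D.~A.~Bignamini, \emph{Stochastic damped wave and Euler--Bernoulli equations with singular locally H\"older continuous drift}, arXiv preprint, 2026.

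\bibitem{AP} A.~Arosio and S.~Panizzi, \emph{On the well-posedness of the Kirchhoff string}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem{BMX} M.~Bagnara, M.~Maurelli and F.~Xu, \emph{No blow-up by nonlinear It\^o noise for the Euler equations}, Electron. J. Probab. 30 (2025).

\bibitem{BH} P.~Baldi and E.~Haus, \emph{On the existence time for the Kirchhoff equation with periodic boundary conditions}, Nonlinearity 33 (2020).

\bibitem{Be} S.~Bernstein, \emph{Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles}, Izv. Akad. Nauk SSSR Ser. Mat. 4 (1940).

\bibitem{BMS} Z.~Brze\'zniak, B.~Maslowski and J.~Seidler, \emph{Stochastic nonlinear beam equations}, Probab. Theory Related Fields 132 (2005).

\bibitem{CDS} F.~Colombini, E.~De Giorgi and S.~Spagnolo, \emph{Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 6 (1979).

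\bibitem{CFH} D.~Crisan, F.~Flandoli and D.~D.~Holm, \emph{Solution properties of a 3D stochastic Euler fluid equation}, J. Nonlinear Sci. 29 (2019).

\bibitem{DS} P.~D'Ancona and S.~Spagnolo, \emph{Global solvability for the degenerate Kirchhoff equation with real analytic data}, Invent. Math. 108 (1992).

\bibitem{DF} G.~Da Prato and F.~Flandoli, \emph{Pathwise uniqueness for a class of SDE in Hilbert spaces and applications}, J. Funct. Anal. 259 (2010).

\bibitem{DT} A.~Debussche and Y.~Tsutsumi, \emph{1D quintic nonlinear Schr\"odinger equation with white noise dispersion}, J. Math. Pures Appl. 96 (2011).

\bibitem{FGL} F.~Flandoli, L.~Galeati and D.~Luo, \emph{Delayed blow-up by transport noise}, Comm. Partial Differential Equations 46 (2021).

\bibitem{FGP} F.~Flandoli, M.~Gubinelli and E.~Priola, \emph{Well-posedness of the transport equation by stochastic perturbation}, Invent. Math. 180 (2010).

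\bibitem{GG1} M.~Ghisi and M.~Gobbino, \emph{Spectral gap global solutions for degenerate Kirchhoff equations}, Nonlinear Anal. 71 (2009).

\bibitem{GG2} M.~Ghisi and M.~Gobbino, \emph{Kirchhoff equations with strong damping}, J. Evol. Equ. 16 (2016).

\bibitem{GV} N.~E.~Glatt-Holtz and V.~C.~Vicol, \emph{Local and global existence of smooth solutions for the stochastic Euler equations with multiplicative noise}, Ann. Probab. 42 (2014).

\bibitem{GH} J.~M.~Greenberg and S.~C.~Hu, \emph{The initial-value problem for a stretched string}, Quart. Appl. Math. 38 (1980).

\bibitem{Li} J.-L.~Lions, \emph{On some questions in boundary value problems of mathematical physics}, in Contemporary Developments in Continuum Mechanics and Partial Differential Equations, North-Holland Math. Stud. 30, 1978.

\bibitem{Ma} R.~Manfrin, \emph{On the global solvability of Kirchhoff equation for non-analytic initial data}, J. Differential Equations 211 (2005).

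\bibitem{Ni} K.~Nishihara, \emph{On a global solution of some quasilinear hyperbolic equation}, Tokyo J. Math. 7 (1984).

\bibitem{PSV} G.~C.~Papanicolaou, D.~W.~Stroock and S.~R.~S.~Varadhan, \emph{Martingale approach to some limit theorems}, in Papers from the Duke Turbulence Conference, Duke Univ. Math. Ser. III, 1977.

\bibitem{Po1} S.~I.~Pohozaev, \emph{On a class of quasilinear hyperbolic equations}, Mat. Sb. 96 (1975).

\bibitem{Po2} S.~I.~Pohozaev, \emph{The Kirchhoff quasilinear hyperbolic equation}, Differ. Uravn. 21 (1985).

\bibitem{Se} R.~T.~Seeley, \emph{Complex powers of an elliptic operator}, in Singular Integrals, Proc. Sympos. Pure Math. 10, Amer. Math. Soc., 1967.

\end{thebibliography}

\end{document}
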